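# Smooth images of complete toric varieties are toric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Occhetta–Wiśniewski conjecture: in characteristic zero, a smooth complete variety that is the image of a complete toric variety is toric. We also prove a version for pairs, and a product decomposition for the Cox rings of singular images.

## 1. Introduction

Lazarsfeld [La] proved that a smooth projective image of $\mathbb P^n$ is a projective space. Occhetta and Wiśniewski [OW, Theorem 1] extended this: a smooth projective variety $Y$ of Picard number one that is the image of a complete toric variety is a projective space. The Occhetta–Wiśniewski conjecture (see [AWZ1, Conjecture 2]) says that $Y$ is toric whatever its Picard number.

Beyond Picard number one, the best previous results I know are the following.

- The conjecture holds for morphisms with connected fibres ([OW, Corollary 1]; see also Tanaka [Ta]).
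- Achinger, Witaszek and Zdanowicz proved it for surfaces and Fano threefolds [AWZ1, AWZ2]; see also Totaro [To, Theorem 7.2]. They also showed that $Y$ always satisfies Bott vanishing, and that the conjecture would follow from their conjecture on Frobenius liftings.
- Sarkar [Sa, Theorem A] proved it for threefolds of Picard number two with $-K_Y$ nef.

We prove the whole conjecture, without assuming projectivity and with a statement for pairs.

**Theorem A.** *Let $f:X\to Y$ be a surjective morphism from a complete toric variety to a smooth complete variety, over an algebraically closed field of characteristic zero. Then $Y$ is toric. Moreover, the toric structure can be chosen so that every prime divisor of $Y$ with torus-invariant preimage in $X$ is torus-invariant.*

For example, every smooth variety that is a quotient of a complete toric variety by a finite group is toric, whether or not the group normalizes the torus. For singular images we obtain the following.

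**Theorem B.** *Let $Y$ be a normal complete complex variety of positive dimension that is the image of a complete toric variety. Then $Y$ has a quasi-étale cover $\widetilde Y$ such that $\mathrm{Cl}(\widetilde Y)$ is free of finite rank and*
$$\mathrm{Cox}(\widetilde Y)=R_1\otimes\dots\otimes R_k .$$
*Each $R_j$ is a finitely generated factorial graded subalgebra whose degrees lie on a single ray. Each $\operatorname{Proj}R_j$ is a finite image of a projective toric variety.*

**Method.** The Cox ring $R$ of $Y$ has a finite extension $S$ that is a toric ring. We study valuations of $R$ all of whose extensions to $S$ are monomial. Under a separation condition, a weighted trace of a toric vector field turns such a valuation into a grading of $R$. A barycentre argument and simple connectedness reduce to this case. Once no new grading can be produced, $R$ splits into factors graded by $\mathbb N$, and Mori theory shows that these are polynomial rings.

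Several ingredients have precedents. Traces of differential forms were used for Bott vanishing by Kawakami and Totaro [KT]. Recognizing toric varieties by their polynomial Cox rings goes back to Cox and to Hu and Keel [HK]. Section 6 follows the strategy of [La, OW], with a monodromy argument in the spirit of Hwang and Mok [HM].

### Conventions and standard facts

We work over $\mathbb C$. This suffices for Theorem A: the data are defined over a countable algebraically closed field $k_0$, which embeds in $\mathbb C$, and an isomorphism with a toric variety over $\mathbb C$ can be spread out and specialized to $k_0$, together with the finitely many divisors in question.

Toric varieties are normal. A *quasi-étale cover* is a finite surjective morphism of normal varieties that is unramified in codimension one. We say that $V$ *has no quasi-étale covers* if all of them are isomorphisms. By purity of the branch locus, this means that $\pi_1(V_{\rm reg})$ has no nontrivial finite quotient. The property is preserved by products. It holds for smooth complete unirational varieties, by Serre's theorem [Se] applied to a smooth projective model.

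Valuations are $\mathbb Q$-valued and trivial on $\mathbb C$. Let $M$ be a lattice, $w\in\operatorname{Hom}(M,\mathbb Q)$, and $h=\sum h_u\chi^u\in\mathbb C[M]$. The *monomial valuation* $\nu_w$ and the derivation $\xi_w$ are defined by
$$\nu_w(h)=\min\{w(u):h_u\ne0\},\qquad \xi_w(\chi^u)=w(u)\chi^u .$$
We write $\mathrm{in}_w(h)$ for the sum of the terms of $h$ of least $w$-weight. A *monomial* is a nonzero scalar multiple of some $\chi^u$.

We use two standard facts.

**(F1) Log orders.** For a divisorial valuation $\nu=c\cdot\mathrm{ord}_E$ and a nonzero rational top form $\eta$, put $\ell_\nu(\eta)=c(1+\mathrm{ord}_E\,\eta)$. This number is unchanged when $\nu$ is extended and $\eta$ is pulled back to a finite field extension [KM, proof of 5.20]. If $\omega$ is an invariant volume form on a torus, then $\ell_\nu(\omega)\ge0$, with equality exactly when $\nu$ is monomial. Indeed, $\ell_\nu(\omega)$ is the log discrepancy with respect to the boundary of a smooth toric compactification.

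**(F2) Abhyankar's lemma** [SGA1, XIII, §5]. Let $\kappa$ be algebraically closed of characteristic zero. Every finite étale cover of $\operatorname{Spec}\kappa[[t_1,\dots,t_k]][1/t_1\cdots t_k]$ splits after adjoining $t_1^{1/e},\dots,t_k^{1/e}$ for some $e$.

## 2. The algebraic theorem and total weights

Sections 2–4 prove the following.

**Theorem C.** *Let $\deg:M\to A$ be a homomorphism of lattices. Let $\sigma_0\subset M_{\mathbb Q}$ be a full-dimensional strictly convex polyhedral cone that meets $\ker(\deg)_{\mathbb Q}$ only in $0$. Let $R\subset\mathbb C[\sigma_0\cap M]$ be an $A$-graded subalgebra over which $\mathbb C[\sigma_0\cap M]$ is finite. Assume that $R$ is factorial and that $Z=\operatorname{Spec}R$ has no quasi-étale covers.*

*Then $R=R_1\otimes\dots\otimes R_k$ for finitely generated factorial subalgebras $R_j\neq\mathbb C$ with the following properties.*

1. *$R_j$ is $\mathbb N$-graded with $(R_j)_0=\mathbb C$, and there is $\lambda_j\in A\setminus0$ with $(R_j)_n\subset R_{n\lambda_j}$ for all $n$. The degrees occurring in $R_j$ have greatest common divisor $1$.*
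2. *$\operatorname{Proj}R_j$ is a finite image of a projective toric variety.*
3. *If a prime element $s\in R$ is a monomial, then $\mathbb C[s]$ is one of the $R_j$.*

### Presentations

We will vary the embedding of $R$. A *presentation* is a finite injective homomorphism of $A$-graded algebras
$$\iota:R\to S=\mathbb C[\sigma\cap M],$$
where $\sigma\subset\sigma_0$ is a polyhedral cone, which sends every $s$ as in (3) to a monomial. The cone $\sigma$ is automatically full-dimensional. The given inclusion is a presentation.

Fix a presentation and regard $R$ as a subring of $S$. Put
$$T=\operatorname{Spec}\mathbb C[M],\qquad N=\operatorname{Hom}(M,\mathbb Q),\qquad N_\iota=\{w\in N:\xi_w(R)\subset R\}.$$
Let $\pi:M\to\Lambda$ be the quotient by $M\cap N_\iota^\perp$. Then $N_\iota=\operatorname{Hom}(\Lambda,\mathbb Q)$, and $R$ is a $\Lambda$-graded subring of $S$. The map $\deg$ factors through $\pi$. Hence the graded pieces of $S$ are finite-dimensional and $S_0=\mathbb C$. Until the end of Section 4, "homogeneous" refers to $\Lambda$ unless stated otherwise.

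Let $K\subset F$ be the fraction fields of $R\subset S$, and put $\delta=[F:K]$. Let $L/K$ be a Galois closure, with group $G$, and let $g_1,\dots,g_\delta:F\to L$ be the $K$-embeddings. An element $h\in S$ satisfies its characteristic equation
$$h^\delta+c_1h^{\delta-1}+\dots+c_\delta=0,\qquad c_j\in R. \tag{2.1}$$
If $h\in S_\lambda$, then $c_j\in R_{j\lambda}$, by equivariance under the torus $\operatorname{Spec}\mathbb C[\Lambda]$.

### The Jacobian

Since $R$ is factorial, the canonical bundle of $Z_{\rm reg}$ has a generator $\theta$. It is unique up to a scalar, because $R^*=\mathbb C^*$. Let $\omega$ be an invariant volume form on $T$, and define
$$\theta=J\omega,\qquad P=\mathrm{Norm}_{F/K}(J).$$
The *toric primes* of $S$ are the height one primes given by the facets of $\sigma$. Their intersection $I$ is spanned by the monomials with exponent in the interior of $\sigma$.

**Lemma 2.1.**

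(a) *$J$ is a homogeneous element of $I$.*

(b) *$\mathrm{Tr}_{F/K}(h/J)\in R$ for every $h\in I$.*

(c) *$S[1/P]=\mathbb C[M][1/P]$. The integral closure $B$ of $R[1/P]$ in $L$ is unramified in codimension one over $R[1/P]$, and is finite étale over $S[1/P]$.*

*Proof.* The uniqueness of $\theta$ makes $J$ an eigenvector of $\operatorname{Spec}\mathbb C[\Lambda]$. Let $\mathfrak q$ be a height one prime of $S$ with ramification index $e$ over $R$. Then $\mathrm{ord}_{\mathfrak q}\theta=e-1$. So $\mathrm{ord}_{\mathfrak q}J$ is $e$ if $\mathfrak q$ is toric, and $e-1$ otherwise. This proves (a).

It also gives $\mathrm{ord}_{\mathfrak q}(h/J)\ge1-e$ for $h\in I$. Thus $h/J$ lies in the inverse different at every height one prime of $R$, which proves (b).

Since $J$ divides $P$ in $S$, the scheme $\operatorname{Spec}S[1/P]$ is open in $T$ and is unramified in codimension one over $R[1/P]$. The Galois closure is then also unramified in codimension one. Purity over the regular ring $S[1/P]$ gives (c). ∎

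### Total weights

Two valuations of $F$ are *conjugate* if they agree on $K$. If $\tilde\nu$ extends $\nu$ to $L$, then the conjugates of $\nu$ are the $\tilde\nu\circ g_i$, possibly with repetitions.

Call $w\in N$ *total* if all conjugates of $\nu_w$ are monomial. Write $w'\sim w$ if $\nu_{w'}$ is conjugate to $\nu_w$. Put
$$\alpha(w)=\nu_w(J),\qquad \Phi(w)=\{u\in\operatorname{supp}J: w(u)=\alpha(w)\}.$$
Call total weights $w_1,\dots,w_k$ *compatible* if $\bigcap_i\Phi(w_i)\ne\emptyset$.

**Lemma 2.2.**

(a) *We have $\nu_w(P)\le\delta\alpha(w)$, with equality if and only if $w$ is total. If $w'\sim w$, then $\alpha(w')=\alpha(w)$.*

(b) *Let $w_1,\dots,w_k$ be compatible total weights, and let $w=\sum a_iw_i$ with $a_i\in\mathbb Q_{\ge0}$. Then $w$ is total, $\alpha(w)=\sum a_i\alpha(w_i)$, and $\Phi(w)\supset\bigcap\Phi(w_i)$. Moreover, some exponent of $P$ minimizes all the $w_i$ on $\operatorname{supp}P$.*

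(c) *Every $w\in N_\iota$ is total, has $\Phi(w)=\operatorname{supp}J$, and is conjugate only to itself.*

*Proof.* (a) We may assume $w\neq0$. Let $\nu_i=\tilde\nu_w\circ g_i$. Since $\theta$ is defined over $K$, (F1) gives
$$\nu_i(J)+\ell_{\nu_i}(\omega)=\ell_{\nu_i}(\theta)=\ell_{\nu_w}(\theta)=\alpha(w).$$
Hence $\nu_i(J)\le\alpha(w)$, with equality exactly when $\nu_i$ is monomial. Now use $\nu_w(P)=\sum_i\nu_i(J)$.

(b) The statements about $\alpha$ and $\Phi$ follow by evaluating at a point of $\bigcap\Phi(w_i)$. Then
$$\delta\alpha(w)\ge\nu_w(P)\ge\sum a_i\nu_{w_i}(P)=\delta\alpha(w),$$
so $w$ is total. Equality for $a_1=\dots=a_k=1$ gives the last assertion.

(c) Both $J$ and $P$ are homogeneous, and the degree of $P$ is $\delta$ times that of $J$. This gives the first two assertions. Now take $h=\chi^u$ in (2.1), with $u\in\sigma\cap M$. Every nonzero $c_j$ has value $jw(u)$, and $c_\delta\ne0$. So all roots of (2.1) have value $w(u)$. Thus any $w'\sim w$ agrees with $w$ on $\sigma\cap M$. ∎

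## 3. Total weights come from gradings

Call a total weight $b$ *isolated* if $\Phi(b)\cap\Phi(b')=\emptyset$ for all $b'\sim b$ with $b'\ne b$.

**Lemma 3.1.** *If $b$ is isolated, there is a presentation $\iota'$ with $N_{\iota'}\supset N_\iota+\mathbb Qb$.*

*Proof.* Put $v=\nu_b|_K$ and $\varepsilon=\mathrm{in}_b(J)/J$. Since $b$ is isolated,
$$\nu_b(\varepsilon-1)>0,\qquad \nu_{b'}(\varepsilon)>0\quad\text{for }b'\sim b,\ b'\ne b. \tag{3.1}$$
By Lemma 2.1, $c=\mathrm{Tr}(\varepsilon)$ lies in $R_0=\mathbb C$. Let $m\ge1$ be the number of indices $i$ with $\tilde\nu_b\circ g_i=\nu_b$. By (3.1), $v(c-m)>0$. Hence $c=m\ne0$.

Define
$$\partial(r)=c^{-1}\,\mathrm{Tr}\big(\varepsilon\,\xi_b(r)\big),\qquad r\in R .$$
By Lemma 2.1(b) and the $K$-linearity of the trace, $\partial$ is a derivation of $R$. It preserves each $R_\lambda$.

Let $r\ne0$ and $a=v(r)$. Then
$$\partial r-ar=c^{-1}\,\mathrm{Tr}\big(\varepsilon\,(\xi_br-ar)\big).$$
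We have $\nu_b(\xi_br-ar)>a$. The support of $\xi_br-ar$ lies in that of $r$, so $\nu_{b'}(\xi_br-ar)\ge a$ for every $b'\sim b$. Together with (3.1), this gives
$$v\big(\partial r-v(r)\,r\big)>v(r). \tag{3.2}$$

On the finite-dimensional space $R_\lambda$, the valuation $v$ takes finitely many finite values $a$. By (3.2), the product of the operators $\partial-a$ over these distinct values kills $R_\lambda$. So $\partial$ is diagonalizable. Its eigenspaces form an algebra grading $R=\bigoplus_{a\in\mathbb Q}R^a$, compatible with the $\Lambda$-grading. By (3.2) again, $v=a$ on $R^a\setminus0$.

Define $\iota'(r)=\mathrm{in}_b(r)$ for $r\in R^a$, and extend linearly. This is an injective homomorphism of $\Lambda$-graded algebras $R\to S$. Its image is stable under $\xi_b$. It contains $\mathrm{in}_b(r)$ for every $r\in R$, since $r$ and its lowest eigencomponent have the same initial form. If $s\in R$ is a monomial, then $s$ is an eigenvector of $\partial$, and $\iota'(s)=s$.

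Put
$$\sigma'=\{u\in\sigma: b(u)\le b'(u)\text{ for all }b'\sim b\}.$$
If $u$ is an exponent of $\mathrm{in}_b(r)$, then $b(u)=v(r)=\nu_{b'}(r)\le b'(u)$. Hence $\iota'(R)\subset\mathbb C[\sigma'\cap M]$.

Conversely, let $u\in\sigma'\cap M$ and take $h=\chi^u$ in (2.1). All roots have value at least $b(u)$, so $v(c_j)\ge jb(u)$. The part of (2.1) of $b$-weight $\delta b(u)$ is a monic equation for $\chi^u$ whose other coefficients are $0$ or $\mathrm{in}_b(c_j)$. So $\mathbb C[\sigma'\cap M]$ is finite over $\iota'(R)$, and $\iota'$ is the required presentation. ∎

The next lemma says that conjugation respects sums of compatible weights.

**Lemma 3.2.** *Let $w_1,\dots,w_k$ be distinct compatible total weights. Every conjugate of $w_1+\dots+w_k$ has the form $w_1'+\dots+w_k'$, where $w_i'\sim w_i$ and the $w_i'$ are distinct.*

*Proof.* After a common rescaling, the $w_i$ are integral on $M$. Let $\overline F$ be an algebraic closure of $F$, and put
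$$O_e=\overline F[[t_1^{1/e},\dots,t_k^{1/e}]],\qquad t=t_1\cdots t_k .$$
Define
$$\varphi:\mathbb C[M]\to O_1[1/t],\qquad \chi^u\mapsto\chi^u\,t_1^{w_1(u)}\cdots t_k^{w_k(u)},$$
where $\chi^u$ on the right is a coefficient in $\overline F$. No terms cancel, because the $\chi^u$ are linearly independent over $\mathbb C$.

By Lemma 2.2(b), $\varphi(P)$ is a Laurent monomial in the $t_i$ times a unit of $O_1$. So $\varphi$ extends to $S[1/P]$. By Lemma 2.1(c) and (F2), it extends further to $\varphi:B\to O_e[1/t]$ for some $e$. This map is injective, since $B$ is a domain integral over $S[1/P]$. It therefore extends to the fraction field $L$.

Let $g\in G$ and $u\in M$. Since $B$ is $G$-stable, $g\chi^u$ is a unit of $B$. Hence
$$\varphi(g\chi^u)=t_1^{w_1^g(u)}\cdots t_k^{w_k^g(u)}\cdot(\text{a unit of }O_e) \tag{3.3}$$
for certain $w_i^g\in N$.

For $a\in\mathbb Q_{\ge0}^k$, let $\mu_a$ be the monomial valuation of $O_e$ over $\overline F$ with $\mu_a(t_i)=a_i$. Then $\mu_a\circ\varphi$ extends $\nu_{\sum a_iw_i}$ to $L$. The conjugates of $\nu_{\sum a_iw_i}$ are therefore the valuations $\mu_a\circ\varphi\circ g|_F$. They are monomial by Lemma 2.2(b), and (3.3) identifies their weights. So the conjugates of $\sum a_iw_i$ are exactly the $\sum a_iw_i^g$, for $g\in G$.

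In particular $w_i^g\sim w_i$. Suppose that $w_i^g=w_j^g$. Then every rational point of the segment $[w_i,w_j]$ is conjugate to $w_i^g$. There are only finitely many conjugates, so $i=j$. ∎

The absence of quasi-étale covers enters in the following lemma.

**Lemma 3.3.** *If $w$ and $-w$ are total and compatible, then $w\in N_\iota$.*

*Proof.* We may assume $w\ne0$ and $w(M)=\mathbb Z$. By Lemma 2.2(b), $w$ is constant on $\operatorname{supp}P$. Thus $\operatorname{Spec}S[1/P]=\mathbb G_m\times V$, with $V$ open in a torus, and $\xi_w=t\,\partial/\partial t$ for the coordinate $t$ of $\mathbb G_m$. Let $\xi$ be the unique extension of $\xi_w$ to $L$.

A finite index subgroup of $\mathbb Z\times\pi_1(V)$ contains a product of finite index subgroups. So $B$ embeds over $S[1/P]$ in $\mathcal O(V')[t^{\pm1/e}]$, for some $e$ and some connected finite étale cover $V'\to V$. Every unit of this ring is a power of $t^{1/e}$ times a unit on $V'$. Hence for each $g\in G$ there is $w^g\in N$ with
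$$\xi(g\chi^u)=w^g(u)\,g\chi^u\qquad(u\in M).$$

Let $\mathfrak Q$ be a height one prime of the integral closure of $R$ in $L$, with local ring $(O,\mathfrak m)$. Let $g\ne1$ lie in its inertia group. We claim that $w^g=w$.

By Lemma 2.1(c), $P\in\mathfrak Q$. So $\mathfrak q=\mathfrak Q\cap S$ is a minimal prime of $PS$, and is homogeneous for the grading by $w$. Thus $\xi$ preserves $S_{\mathfrak q}$ and its maximal ideal. In characteristic zero such logarithmic derivations lift to finite extensions of discrete valuation rings. Hence $\xi$ preserves $O$ and $\mathfrak m$.

The element $g$ acts trivially on $O/\mathfrak m$, and by a root of unity on $\mathfrak m/\mathfrak m^2$. Therefore $g\chi^u/\chi^u=\zeta(1+z)$, with $\zeta$ a root of unity and $z\in\mathfrak m$. Taking logarithmic derivatives,
$$w^g(u)-w(u)=\frac{\xi(z)}{1+z}\in\mathfrak m\cap\mathbb Q=0 .$$
This proves the claim.

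So $g^{-1}\xi g$ and $\xi$ agree on $F$, and hence on $L$. The inertia groups generate $G$, because $Z$ has no quasi-étale covers. Thus $\xi$ commutes with $G$. It therefore preserves $K$, and so it preserves $K\cap S=R$. ∎

**Proposition 3.4.** *Choose a presentation with $\dim N_\iota$ maximal. Then every total weight lies in $N_\iota$.*

*Proof.* Let $w$ be total. Among the compatible sets of conjugates of $w$, choose one, $\{w_1,\dots,w_k\}$, with the largest number of elements. By Lemma 2.2, $b=\sum w_i$ is total and $\alpha(b)=k\alpha(w)$.

We claim that $b$ is isolated. Let $b'\sim b$ and $u\in\Phi(b)\cap\Phi(b')$. Write $b'=\sum w_i'$ as in Lemma 3.2. Each of the numbers $w_i(u)$ and $w_i'(u)$ is at least $\alpha(w)$, while
$$\sum w_i(u)=\sum w_i'(u)=k\alpha(w).$$
So they all equal $\alpha(w)$, and $\{w_i\}\cup\{w_i'\}$ is compatible. The $w_i'$ are distinct, so maximality of $k$ forces $\{w'_i\}=\{w_i\}$. Hence $b'=b$.

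By Lemma 3.1 and maximality of $\dim N_\iota$, we have $b\in N_\iota$. By Lemma 2.2(c), the weights $-b,w_1,\dots,w_k$ are total and compatible. Hence
$$-w_1=-b+w_2+\dots+w_k$$
is total and compatible with $w_1$. Lemma 3.3 gives $w_1\in N_\iota$. Finally, $w=w_1$ by Lemma 2.2(c). ∎

## 4. Proof of Theorem C

Fix a presentation as in Proposition 3.4. The cone $\pi(\sigma)$ is strictly convex, because $\sigma$ is strictly convex and meets $\ker\pi_{\mathbb Q}$ only in $0$. Let $\sigma_1,\dots,\sigma_k$ be the preimages in $\sigma$ of the extremal rays of $\pi(\sigma)$. They are faces of $\sigma$.

**Step 1: $\sigma=\sigma_1+\dots+\sigma_k$.**

Suppose that $u$ spans an extremal ray of $\sigma$, but $\pi(u)$ does not span an extremal ray of $\pi(\sigma)$. Write $\pi(u)=\lambda+\mu$, with $\lambda,\mu\in\pi(\sigma)$ and $\lambda$ not proportional to $\pi(u)$. After multiplying $u,\lambda,\mu$ by a positive integer, we may assume that $S_\lambda\ne0$ and that $\bigoplus_{j\ge0}R_{j\lambda}$ is generated by $R_\lambda$.

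Put $\mathfrak a=R_\lambda R$. By (2.1), the ideal $\mathfrak aS$ has the same integral closure as the monomial ideal $S_\lambda S$. So the normalized blow-up $X^+$ of $\mathfrak aS$ is the toric variety of the Newton polyhedron
$$Q=\operatorname{conv}\big(\sigma\cap M\cap\pi^{-1}(\lambda)\big)+\sigma .$$
The zero locus of $\mathfrak a$ on $X^+$ is $T$-invariant. Also, $X^+$ is the normalization in $F$ of the normalized blow-up $Z^+$ of $\mathfrak a$.

Let $w$ be the primitive inner normal of a facet of $Q$. It is nonnegative on $\sigma$. We claim that $w(u)\ge\min_Qw$. This is clear if $\min_Qw=0$.

Otherwise, $\mathfrak a$ vanishes on the divisor of $X^+$ given by $w$. The conjugates of $\nu_w$ come from the prime divisors of $X^+$ with the same image in $Z^+$. The ideal $\mathfrak a$ vanishes on these too, so they are $T$-invariant. Thus $w$ is total. By Proposition 3.4, $w=\gamma\circ\pi$ for a linear form $\gamma$, which is nonnegative on $\pi(\sigma)$. Then $w(u)\ge\gamma(\lambda)=\min_Qw$, as claimed.

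It follows that $u\in Q$. So $u=u'+u''$ with $u',u''\in\sigma$ and $\pi(u')=\lambda$. This contradicts the extremality of $u$.

**Step 2: the sum is direct.**

Put $S_j=\mathbb C[\sigma_j\cap M]$ and $R_j=R\cap S_j$. A supporting linear form of the ray $\pi(\sigma_j)$ gives nonnegative gradings of $S$ and $R$ with degree zero parts $S_j$ and $R_j$. Hence $R_j$ is finitely generated, $S_j$ is finite over $R_j$, and:

$(*)$ every divisor in $R$ of a nonzero element of $R_j$ lies in $R_j$.

In particular $R_j$ is factorial. It is also algebraically closed in $R$, since a nonzero algebraic element divides the nonzero constant term of an equation.

Let $\mathfrak q$ be a height one prime of $S$, and write $\mathfrak q\cap R=sR$. By integrality and $(*)$,
$$\mathfrak q\cap S_j\ne0\ \Longrightarrow\ s\in R_j. \tag{4.1}$$
Since $R_i\cap R_j=\mathbb C$ for $i\ne j$, this happens for at most one $j$. Applying this to the toric primes, we see that each facet normal of $\sigma$ is nonzero on at most one $\sigma_j$.

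Suppose that $\sum u_j=0$ with $u_j\in\operatorname{span}\sigma_j$. Each facet normal vanishes on all the $u_j$ but possibly one, hence on all of them. The facet normals span $N$, so every $u_j$ is zero. Thus $M_{\mathbb Q}=\bigoplus\operatorname{span}\sigma_j$.

Consequently, $\operatorname{Spec}S\to\prod\operatorname{Spec}S_j$ is finite and surjective, and is an isogeny on the tori. With $Z_j=\operatorname{Spec}R_j$, the map $Z\to\prod Z_j$ is then finite and surjective.

**Step 3: $Z\to\prod Z_j$ is an isomorphism.**

We first show that it is quasi-étale. Let $s\in R$ be prime. If $s\in R_j$ for some $j$, then a uniformizer at $sR$ comes from $\bigotimes R_j$, so there is no ramification at $sR$.

Otherwise, take a prime $\mathfrak q$ of $S$ over $sR$. By (4.1), $\mathfrak q$ maps to the generic point of every $\operatorname{Spec}S_j$. In particular $\mathfrak q$ is not toric, so it is a point of $T$. Hence the composite $\operatorname{Spec}S\to\prod\operatorname{Spec}S_j\to\prod Z_j$ is étale at $\mathfrak q$. Again there is no ramification at $sR$.

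Next, $Z_j$ has no quasi-étale covers. Let $K'$ be the function field of such a cover. By $(*)$, the valuation of a prime $s\in R$ is either trivial on $R_j$ or restricts to the valuation of a prime of $R_j$. So a compositum $KK'$ is unramified over every height one prime of $R$, and hence equals $K$. The integral closure of $R_j$ in $K'$ then lies in $R$, and therefore equals $R_j$.

Thus $\prod Z_j$ has no quasi-étale covers, and $R=\bigotimes R_j$.

**Step 4: properties (1)–(3).**

The $\Lambda$-degrees of $S_j$ lie on one ray, on which the map to $A$ is nonzero. This gives (1), after dividing the degrees of $R_j$ by their greatest common divisor. The finite surjection $\operatorname{Proj}S_j\to\operatorname{Proj}R_j$ gives (2).

Let $s$ be as in (3). It is a monomial in our presentation, so all primes of $S$ over $sR$ are toric. Let $w$ be the facet normal of one of them. Then $w$ is total, so it factors through $\pi$. Choose $j$ with $w|_{\sigma_j}\ne0$. Since $\pi(\sigma_j)$ is a ray, $w$ is positive on $\sigma_j\setminus0$. So $s$ divides every homogeneous element of $R_j$ of positive degree. By $(*)$, the homogeneous element $s$ generates the irrelevant ideal of $R_j$. Hence $R_j=\mathbb C[s]$. ∎

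## 5. Cox rings and the proof of Theorem B

Let $f:X\to Y$ be a surjection from a complete toric variety to a normal complete variety of positive dimension. Blanchard's lemma [BSU, Proposition 4.2.1] says that the action of a connected algebraic group descends along a proper morphism $h$ with $h_*\mathcal O=\mathcal O$. So the middle term of the Stein factorization of $f$ is toric, and invariant preimages of divisors remain invariant there. **We may therefore assume that $f$ is finite.**

Write $T_X$ and $M_X$ for the torus of $X$ and its character lattice. Write $D_\rho$ for the invariant prime divisors and $v_\rho$ for the primitive ray generators.

We use the following facts [ADHL, §§1.4.1, 1.6.1, 1.6.3]. Suppose that $\mathrm{Cl}(Y)$ is free of finite rank, and choose a group $A$ of Weil divisors mapping isomorphically onto it. Then the Cox ring
$$R=\bigoplus_{E\in A}H^0(Y,\mathcal O(E))$$
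is factorial, and the canonical section of a prime divisor is a prime element. Put $H=\operatorname{Spec}\mathbb C[A]$. If $R$ is finitely generated, then $Z=\operatorname{Spec}R$ contains an $H$-stable open set $U$, with complement of codimension at least two, which is a principal $H$-bundle over $Y_{\rm reg}$.

**Proposition 5.1.** *Suppose that $Y$ has no quasi-étale covers. Then $\mathrm{Cl}(Y)$ is free of finite rank, and the Cox ring $R$ has an embedding satisfying the hypotheses of Theorem C. Under it, the canonical section of any prime divisor with $T_X$-invariant preimage is a monomial.*

*Proof.* A nonzero torsion class in $\mathrm{Cl}(Y)$ would define a nontrivial quasi-étale cover. So $\mathrm{Cl}(Y)$ is torsion-free. Since $f_*f^*$ is multiplication by $\deg f$, the map $f^*$ embeds it in the finitely generated group $\mathrm{Cl}(X)$.

Choose linear forms $a_\rho:A\to\mathbb Z$ with $f^*E\sim\sum a_\rho(E)D_\rho$. Put $M=M_X\oplus A$, let $\deg$ be the projection to $A$, and put
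$$\sigma_0=\{(m,E)\in M_{\mathbb Q}:v_\rho(m)+a_\rho(E)\ge0\text{ for all }\rho\}.$$
Then
$$R\subset\bigoplus_{E\in A}H^0(X,\mathcal O(f^*E))\cong\mathbb C[\sigma_0\cap M].$$

Since $X$ is complete, $\sigma_0$ meets $\ker(\deg)_{\mathbb Q}$ only in $0$. If $\pm(m,E)\in\sigma_0\cap M$, then $f^*E\sim0$, so $E=0$ and $m=0$. Thus $\sigma_0$ is strictly convex. For $E\sim\sum f(D_\rho)$, the class of $f^*E-\sum D_\rho$ is effective. So some $(m,E)$ satisfies all the inequalities strictly, and $\sigma_0$ is full-dimensional.

For $h\in H^0(X,\mathcal O(f^*E))$, the $j$-th coefficient of its characteristic polynomial over $\mathbb C(Y)$ lies in $H^0(Y,\mathcal O(jE))$. Hence $\mathbb C[\sigma_0\cap M]$ is finite over $R$. By the Artin–Tate lemma, $R$ is finitely generated. A section whose divisor on $X$ is invariant is a monomial.

Finally, the exact sequence $\pi_1(H)\to\pi_1(U)\to\pi_1(Y_{\rm reg})\to1$ shows that every finite quotient of $\pi_1(U)$ is abelian. We have $\operatorname{Pic}U=0$ and $\mathcal O(U)^*=\mathbb C^*$. By Kummer theory, $U$ has no nontrivial connected cyclic étale cover. So $Z$ has no quasi-étale covers. ∎

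*Proof of Theorem B.* Let $Y'\to Y$ be a quasi-étale cover. The normalization $X'$ of $X$ in a compositum of $\mathbb C(X)$ and $\mathbb C(Y')$ is finite over $Y'$ and quasi-étale over $X$. Over $T_X$ it is étale, hence an isogeny. So $X'$ is toric, and is given by a sublattice of the cocharacter lattice of $T_X$. This sublattice contains every $v_\rho$, because there is no ramification along $D_\rho$.

The $v_\rho$ generate a subgroup of finite index. So the degrees of $X'\to X$ and $Y'\to Y$ are bounded. Let $\widetilde Y$ be a quasi-étale cover of maximal degree. It has no quasi-étale covers and is a finite image of a complete toric variety. Apply Proposition 5.1 and Theorem C. ∎

## 6. Picard number one

The next statement is [OW, Theorem 1]. The argument in the arXiv version of [OW] uses its Lemma 2, by which each relevant divisor meets every component of the preimage of a curve in a covering family. This fails for arbitrary covering families, for instance for the tangent lines to the branch conic of the double cover $\mathbb P^1\times\mathbb P^1\to\mathbb P^2$. We therefore include a proof that allows reducible preimages.

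We use the theorem of Cho, Miyaoka and Shepherd-Barron [CMS, Corollary 0.4]: a smooth projective uniruled $n$-fold is $\mathbb P^n$ if every rational curve through a general point has anticanonical degree at least $n+1$.

**Proposition 6.1.** *Let $f:X\to Y$ be a finite surjection from a complete toric variety to a smooth projective $n$-fold of Picard number one. Then $Y\cong\mathbb P^n$.*

*Proof.* The variety $Y$ is unirational, hence Fano, and it has no quasi-étale covers. Suppose that $Y\not\cong\mathbb P^n$. Then rational curves of anticanonical degree at most $n$ cover $Y$. So there is an irreducible open set $\mathcal H\subset\operatorname{Hom}(\mathbb P^1,Y)$ of nonconstant free maps of degree at most $n$, and the evaluation $\mathbb P^1\times\mathcal H\to Y$ is smooth [Ko, II.3.5.4, II.3.10].

For $\varphi\in\mathcal H$, the nef bundle $\varphi^*T_Y$ has a summand of degree at least two. It must therefore also have a trivial summand. So $\varphi^*\Omega_Y$ is the sum of a nonzero trivial bundle and negative line bundles.

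Put $\partial X=X\setminus T_X$. Let $\Delta$ be the reduced divisor formed by the branch locus and $f(\partial X)$. Put $Y^\circ=Y\setminus\Delta$ and $X^\circ=f^{-1}(Y^\circ)$.

Call $x\in f^{-1}(\Delta)$ *ordinary* if $\Delta$ is smooth at $f(x)$. Near such a point, $X$ is smooth, and in analytic coordinates
$$f(z)=(z_1^e,z_2,\dots,z_n),\qquad f^{-1}(\Delta)=\{z_1=0\}.$$
Let $\tau_x$ be the local deck transformation $z_1\mapsto\exp(2\pi i/e)z_1$. Since the evaluation is smooth, we may shrink $\mathcal H$ so that $\varphi^*\Delta$ is reduced for all $\varphi\in\mathcal H$. Then $\varphi$ meets $\Delta$ transversally at smooth points, and $\mathbb P^1\times_YX$ is a smooth, possibly disconnected, curve.

Identify $V=M_X\otimes\mathbb C$ with the space of invariant one-forms on $T_X$. For $x\in X^\circ$, let $\beta_x:V\to T^*_{f(x)}Y$ be the isomorphism induced by $f$.

**Step 1: sections along a lifted curve.** Let $C$ be a component of $\mathbb P^1\times_YX$, with projections $p:C\to\mathbb P^1$ and $\psi:C\to X$. Put
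$$V_C=\{u\in V:v_\rho(u)=0\text{ whenever }D_\rho\text{ meets }\psi(C)\}.$$
We claim that pull-back identifies $H^0(\mathbb P^1,\varphi^*\Omega_Y)$ with $V_C$. Consider the inclusions
$$p^*\varphi^*\Omega_Y\subset\psi^*\Omega_X\subset\psi^*\Omega_X(\log\partial X)=V\otimes\mathcal O_C .$$
By the splitting type, the first sheaf has the same global sections as $\varphi^*\Omega_Y$. Taking residues shows that the sections of the second are the elements of $V_C$.

An element $u\in V_C$ is a combination of forms $d\log\chi^m$ with $\chi^m$ invertible, hence constant, on $C$. So $u$ maps to zero in $\Omega_C$. At a point of $C$ over $\Delta$, the function $z_1$ is a coordinate on $C$, and $z_2,\dots,z_n$ are functions of $z_1^e$. It follows that the $dz_1$-coefficient of $u$ along $C$ is divisible by $z_1^{e-1}$. Thus $u$ is a section of $p^*\varphi^*\Omega_Y$, which proves the claim.

**Step 2: stability under deck transformations.** Call a subspace $V'\subset V$ *admissible* if every component $D$ of $f^{-1}(\Delta)$ that meets $T_X$ has an ordinary point $x\in D\cap T_X$ at which $V'\subset T_x^*X$ is $\tau_x$-stable. We show that $V_C$ is admissible.

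Suppose that $D$ meets $\psi(C)$ at $x$. Then $x$ is ordinary and lies in $T_X$. By Step 1, $V_C$ lies in the image of $df_x^*$, which $\tau_x$ fixes pointwise.

Suppose instead that $D$ misses $\psi(C)$. Let $h\in\mathbb C[M_X]$ be a reduced equation of $D\cap T_X$, and put $d_\rho=\deg\psi^*D_\rho\ge0$. For an exponent $m$ of $h$, the divisor of $\chi^m/h$ on $C$ has degree
$$0=\sum_\rho d_\rho\big(v_\rho(m)-\nu_{v_\rho}(h)\big).$$
All terms are nonnegative, so they all vanish. After dividing $h$ by a monomial, its exponents therefore lie in $V_C$. At an ordinary point $x\in D\cap T_X$, the space $V_C$ then contains $dh$, a nonzero multiple of $dz_1$. Any subspace containing $dz_1$ is $\tau_x$-stable.

**Step 3: a constant tuple of subspaces.** Take a small ball $W\subset Y^\circ$ in the image of the evaluation, with sheets $x_1,\dots,x_r:W\to X^\circ$. Given $y\in W$, choose $\varphi\in\mathcal H$ and $t\in\mathbb P^1$ with $\varphi(t)=y$. Let $V_i=V_C$ for the component $C$ through $(t,x_i(y))$. Then:

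- (i) the $V_i$ are nonzero and admissible;
- (ii) every $v_\rho$ vanishes on some $V_i$;
- (iii) $\beta_{x_i(y)}(V_i)$ is independent of $i$.

Properties (i) and (iii) follow from Steps 1 and 2. For (ii), the ample divisor $f(D_\rho)$ meets $\varphi(\mathbb P^1)$, and every component $C$ contains some $(t,x_i(y))$.

Only finitely many tuples $(V_1,\dots,V_r)$ can occur. For a fixed tuple, (iii) is a closed analytic condition on $y$. Hence one tuple satisfies (i), (ii), and also (iii) for all $y\in W$. Fix this tuple.

**Step 4: monodromy.** Define a morphism $\gamma$ from $X^\circ$ to a Grassmann bundle of $T^*Y$ by $\gamma(x)=\beta_x(V_1)$. We show that $\gamma$ factors through $f$.

Each connected component of $X^\circ\times_{Y^\circ}X^\circ$ contains the open set $\{(x_i(y),x_1(y)):y\in W\}$ for some $i$. On that set, the map $(x,x')\mapsto\beta_x^{-1}\gamma(x')$ equals $V_i$. So this map is constant on every component.

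Let $D$ be a component of $f^{-1}(\Delta)$, let $x\in D$ be ordinary, and put $\tau=\tau_x$. Apply the previous paragraph to the pairs $(z,\tau z)$, for $z\notin D$ near $x$. We get
$$\tau^*(V_1\otimes\mathcal O)=V'\otimes\mathcal O$$
inside $\Omega_X(\log\partial X)$, for a constant subspace $V'$. By continuity, this also holds at $x$.

If $D\subset\partial X$, then $\tau$ acts trivially on the fibre at $x$, which has basis $dz_1/z_1,dz_2,\dots,dz_n$. Otherwise, choose $x$ using the admissibility of $V_1$. In both cases $V'=V_1$, which means that $\gamma\circ\tau=\gamma$.

Let $K_1$ be the function field of the closure of the image of $\gamma$, so that $\mathbb C(Y)\subset K_1\subset\mathbb C(X)$. Its elements are $\tau$-invariant, so their orders along $D$ are divisible by $e$. Thus the normalization of $Y$ in $K_1$ is unramified along the image of every $D$. It is also unramified over $Y^\circ$. Hence it is quasi-étale over $Y$, and $K_1=\mathbb C(Y)$.

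So $\gamma$ is constant on the fibres of $f$. By (iii), $V_i=V_1$ for all $i$. By (ii), every $v_\rho$ vanishes on $V_1$. Hence $V_1=0$, contradicting (i). ∎

## 7. Proof of Theorem A

We may assume that $\dim Y>0$ and that $f$ is finite. Since $Y$ is smooth, complete and unirational, it has no quasi-étale covers. By Proposition 5.1 and Theorem C,
$$Z=\operatorname{Spec}\mathrm{Cox}(Y)=Z_1\times\dots\times Z_k,\qquad Z_j=\operatorname{Spec}R_j .$$
The smooth open set $U\subset Z$ is a principal $H$-bundle over $Y$.

**Step 1: any torus acting on $Z$ and commuting with $H$ preserves $U$.**

An element of its Lie algebra gives an $H$-invariant vector field on $U$. Since $U/H=Y$ is compact, the local flow exists in $U$ for a uniform time, and hence for all time. By uniqueness of flows, $U$ is stable under the torus. In particular, the torus acts on $Y$.

**Step 2: each $R_j$ is a polynomial ring on homogeneous generators.**

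The gradings of the $R_j$ define an action of $\Gamma=\mathbb G_m^k$ on $Z$, and $H$ acts through $(\lambda_1,\dots,\lambda_k):H\to\Gamma$. By Step 1 and Borel's fixed point theorem, $\Gamma$ has a fixed point in $Y$. Let $z=(z_j)\in U$ lie over it. Writing $0$ for the vertex of each $Z_j$, put $\mathcal I=\{j:z_j\ne0\}$.

The orbit $\Gamma z=Hz$ has dimension $|\mathcal I|$, and $H$ acts freely on it. Hence $H\to\mathbb G_m^{\mathcal I}$ is an isomorphism. Put
$$Z^*=\prod_{j\in\mathcal I}(Z_j\setminus0)\times\prod_{j\notin\mathcal I}\{0\}.$$
Points of $\overline{Z^*}\setminus Z^*$ have nontrivial stabilizers in $H$, so they are not in $U$. Thus $Z^*\cap U$ is closed in $U$, and $(Z^*\cap U)/H$ is complete. Its image in
$$Z^*/H=\prod_{j\in\mathcal I}\operatorname{Proj}R_j$$
is nonempty, open and closed. Therefore $Z^*\subset U$. So $Z$ is smooth along $Z^*$, and $H$ acts freely on $Z^*$.

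If $j\notin\mathcal I$, it follows that $Z_j$ is smooth at its vertex. So $R_j$ is a polynomial ring on homogeneous generators. The same holds if $\dim R_j=1$, by normality.

Now let $j\in\mathcal I$ with $\dim R_j\ge2$. Then $Z_j\setminus0$ is smooth and $\mathbb G_m$ acts freely on it. So it is a principal $\mathbb G_m$-bundle over the smooth projective variety $Y_j=\operatorname{Proj}R_j$. Normality gives
$$R_j=\bigoplus_{n\ge0}H^0(Y_j,\mathcal O(n)),$$
and factoriality gives $\operatorname{Pic}Y_j=\mathbb Z\cdot\mathcal O(1)$. By Theorem C(2) and Proposition 6.1, $Y_j$ is a projective space, and $\mathcal O(1)$ is its hyperplane bundle. So $R_j$ is a polynomial ring generated in degree one.

**Step 3: conclusion.**

We have shown that $Z$ is an affine space on which $H$ acts diagonally. By Step 1, the full diagonal torus preserves $U$. It acts on the normal variety $Y=U/H$ with a dense orbit. Hence $Y$ is toric.

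Let $s$ be the canonical section of a prime divisor of $Y$ with invariant preimage in $X$. By Proposition 5.1 and Theorem C(3), $\mathbb C[s]$ is one of the factors $R_j$. So $s$ is one of the coordinates on $Z$, up to a scalar, and the divisor is torus-invariant. ∎
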